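\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sM}{\mathcal M}
\newcommand{\sX}{\mathcal X}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
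\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Zariski dense orbits on threefolds]{The existence of Zariski dense orbits for birational self-maps of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Zariski dense orbit conjecture for birational self-maps of threefolds over any algebraically closed field of characteristic $0$: such a map either has a nonconstant invariant rational function, or has a closed point with Zariski dense orbit.

The new case is that of maps with first dynamical degree one. We reduce it to maps of discrete Painlev\'e type, and treat these by comparing periods modulo a prime with Kummer theory.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $0$. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be a variety of dimension three over $k$ and let $f:X\dashrightarrow X$ be a birational map. Suppose that every rational function $u$ with $u\circ f=u$ is constant. Then every dense open subset $X^0\subseteq X$ contains a $k$-point whose orbit is well defined, stays in $X^0$, and is Zariski dense.
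\end{thm}

This applies in particular to all polynomial automorphisms of $\A^3$ and all Cremona transformations of $\P^3$. It also shows that rational points are potentially dense on any threefold over a number field that carries a map as in the theorem.

Theorem \ref{main} is a case of a conjecture of Medvedev--Scanlon \cite{MS} and Amerik--Bogomolov--Rovinsky \cite{ABR}, which grew out of a conjecture of Zhang \cite{Zh}.

\begin{con}\label{zdo}
A dominant rational self-map of a variety over $k$ with no nonconstant invariant rational function has a $k$-point whose orbit is well defined and Zariski dense.
\end{con}

The conjecture holds for uncountable $k$ by \cite{AC}, and the essential case is $k=\bar\Q$. In arbitrary dimension, Amerik \cite{Am} found points with infinite orbit. The conjecture itself is known for special classes, such as split polynomial maps \cite{MS} and self-maps of abelian varieties \cite{GS}. In dimension two it was proved for birational maps in \cite{X15,BGT}. Xie then proved it for polynomial endomorphisms of the plane \cite{X17} and for endomorphisms of smooth projective surfaces \cite{X25}.

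The closest earlier result is due to Matsuzawa and Xie \cite{MX}, following Matsuzawa and Wang \cite{MW}. They proved Theorem \ref{main} over $\bar\Q$ when the first dynamical degree $\la_1(f)$ is larger than $1$, by producing orbits whose heights grow exponentially. We use their theorem for that case. When $\la_1(f)=1$ there are no such orbits, and this is the case that we settle. Bell and Ghioca \cite{BG} singled it out and proposed a stronger conjecture for it; see Remark \ref{remBG}. We do not treat noninvertible maps, nor Conjecture \ref{zdo} in higher dimension.

\medskip

We now describe the proof when $\la_1(f)=1$. There are only finitely many periodic surfaces, so it is enough to find an orbit which avoids them and does not lie on a curve.

We first show that an iterate of $f$ is semiconjugate to a translation $b\mapsto b+\delta$ of a commutative algebraic group $G$ of positive dimension. This step works in every dimension. It uses a determinant of jets on $X\times X$ which vanishes to high order along the graphs of many iterates of $f$.

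The difficult case is when $G$ is a curve and $f$ has no two-dimensional factor. Then $f$ becomes a semilinear automorphism of a model $V$ of the generic fiber over $G$, and
\begin{itemize}
\item[(i)] either it has finite order on the N\'eron--Severi group of $V$;
\item[(ii)] or it has infinite order there, and $V$ is geometrically rational.
\end{itemize}
In Case (i), the periodic curves are not Zariski dense. Case (ii) is the setting of the discrete Painlev\'e equations \cite{Sa}, such as
$$(t,x,y)\mapsto (t+1,\;y,\;1-x-y+t/y).$$

In Case (ii) we argue arithmetically. An invariant curve that dominates $G$ is an isogeny cover of $G$ to which $\delta$ lifts. By Kummer theory, we can arrange that its degree is prime to a suitable large prime $\ell$. Its points then have period prime to $\ell$ modulo a given prime $p$. On the other hand, $\delta$ has finite order modulo $p$. So an iterate of $f$ acts on the fibers in characteristic $p$, where it preserves an elliptic fibration. This produces points whose period is divisible by $\ell$. A suitable lift of such a point lies on no invariant curve.

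\medskip

Several ideas come from elsewhere. Lemma \ref{diff} is the differentiation argument of Ein--K\"uchle--Lazarsfeld \cite{EKL}. Lemma \ref{round} is an equivariant form of the relation between Seshadri constants and fibrations studied in \cite{HK,AI}. Lemma \ref{zero} follows the pattern of Philippon's zero estimate \cite{Ph}. Our determinant is a relative of the extactic determinants of vector fields \cite{Pe}. The idea of playing a jet determinant on $X\times X$ against a multiplicity bound on $X$ is one that we recall from OpenAI's work on abundance \cite{OAI}; no result of that work is used. Proposition \ref{regular} adapts arguments of Diller and Favre \cite{DF} to semilinear maps. Imposing conditions at several primes at once is the principle behind Xie's adelic topology \cite{X25}.

\medskip

The paper has two parts. Part \ref{part1} contains multiplicity estimates (Section \ref{secmult}), the construction of points with prescribed local behavior (Section \ref{seclocal}), and three lemmas on isogenies and periods (Section \ref{secisog}). In Part \ref{part2} we construct the translation factor (Section \ref{sectrans}), study its generic fiber (Section \ref{secfib}), treat the Painlev\'e case (Section \ref{secpain}), and conclude (Section \ref{secproof}).

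\part{Preliminaries}\label{part1}

We say that $f$ \emph{has no invariant function} if all its invariant rational functions are constant. This property is unchanged by passing to an iterate, or to another algebraically closed field of definition. So we assume from now on that $k$ has finite transcendence degree over $\Q$, and we fix an embedding $k\subset\C$.

Let $f$ be a birational self-map of a variety $X$ of dimension $d$. A \emph{factor} of $f$ is a birational map $g:Y\dashrightarrow Y$ together with a dominant rational map $\pi:X\dashrightarrow Y$ such that $\pi\circ f=g\circ\pi$. We call $f$ \emph{primitive} if it has no factor with $0<\dim Y<d$.

For $X$ projective and $L$ ample, $\la_1(f)=\lim_n((f^n)^*L\cdot L^{d-1})^{1/n}$. This is a birational invariant. If it equals $1$, the same holds for $f^{-1}$ and for every factor of $f$; see \cite{Da}.

A subvariety $Z$ is \emph{periodic} if $f$ is a local isomorphism at the generic points of $Z,f(Z),\dots$ and $f^n(Z)=Z$ for some $n\geq1$. A complex point of $X$ is called \emph{generic} if it lies on no proper subvariety defined over $k$. The group $\Aut(\C/k)$ permutes the generic complex points transitively.

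We will use two known facts about a birational map with no invariant function.
\begin{itemize}
\item[(AC)] Every generic complex point has a Zariski dense orbit \cite{AC}.
\item[(C)] There are only finitely many periodic hypersurfaces \cite{Ca,BRS}.
\end{itemize}

\section{Multiplicities at generic points}\label{secmult}

Let $Y$ be a smooth projective variety of dimension $n\geq 1$ over $k$. A \emph{model} is a smooth projective $k$-variety with a birational morphism to $Y$. Unless stated otherwise, divisors are $\Q$-divisors on models, and we identify them with their pull-backs to higher models. A birational self-map $g$ then acts on divisors by pull-back. We write $D\leq D'$ if $D'-D$ is pseudoeffective. All models have the same generic complex points.

\subsection{Base loci and widths}
Let $D$ be a big divisor on $Y$, let $S$ be a nonempty finite set of generic points, and let $t>0$. Denote by $|D|_{S,t}$ the set of effective $\Q$-divisors on $Y_\C$ that are $\Q$-linearly equivalent to $D$ and have multiplicity at least $t$ at each point of $S$. Let $B_D(S,t)$ be the intersection of their supports. It equals $Y_\C$ if there are no such divisors. The \emph{width} is
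$$w(D,S):=\sup\{t:\ |D|_{S,t}\neq\emptyset\}.$$

If $E$ is the exceptional divisor of the blow-up of $S$, then $w(D,S)$ is the largest $t$ such that $D-tE$ is pseudoeffective. Hence it is increasing, homogeneous, concave and continuous in $D$. When $S$ is a single point we write $w(D)$.

For $D$ nef and big, let $\ep(D)$ be its Seshadri constant at a generic point. We have $D^n\leq w(D)^n$, by counting sections. We also have $D^e\cdot W\geq\ep(D)^e$ for every subvariety $W\subseteq Y_\C$ of dimension $e$ containing a generic point \cite[5.1.9]{Laz}.

\begin{lem}\label{diff}
If $z\in B_D(S,t)$ is generic, then every member of $|D|_{S,t+\tau}$ has multiplicity at least $\tau$ at $z$.
\end{lem}

\begin{proof}
Let $s\in H^0(Y,mD)\otimes_k\C$, viewed as a rational function. For a $k$-derivation $\partial$ of $\C$, set $s^\partial:=(1\otimes\partial)s$. A transcendence basis $u_1,\dots,u_n$ of $k(Y)$ gives local coordinates at every generic point $y$. Writing $s_\alpha$ for the partial derivatives in these coordinates, we have
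$$(s^\partial)_\alpha(y)=\partial\big(s_\alpha(y)\big)-\sum_i\partial\big(u_i(y)\big)\,s_{\alpha+e_i}(y).$$
So passing from $s$ to $s^\partial$ lowers the order of vanishing at $y$ by at most one. The numbers $u_i(z)$ are algebraically independent over $k$, so the values $\partial(u_i(z))$ can be prescribed. Therefore, if $s(z)=0$, some $\partial$ lowers the order at $z$ by exactly one.

Suppose that $s$ has order at least $m(t+\tau)$ on $S$ and order $\nu<m\tau$ at $z$. After $\nu$ such steps we get a section of order at least $mt$ on $S$ which does not vanish at $z$. This contradicts $z\in B_D(S,t)$.
\end{proof}

\subsection{Balanced divisors}
Let $g$ be a birational self-map of $Y$.

\begin{defi}
A nef and big divisor $M$ is \emph{$N$-balanced} for $g$ if $4M-(g^j)^*M$ is $\Q$-linearly equivalent to an effective divisor for all $|j|\leq N$.
\end{defi}

Let $M$ be such a divisor, and replace $Y$ by a model carrying it. For $z$ generic and $|j|\leq N$ we have
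\begin{equation}\label{transport}
z\in B_M(S,t)\ \Longrightarrow\ g^j(z)\in B_M(g^j(S),4t).
\end{equation}
Indeed, choose an effective $R\sim_\Q 4M-(g^j)^*M$ defined over $k$. If $\Delta\in|M|_{g^j(S),4t}$, then $\frac14((g^j)^*\Delta+R)$ belongs to $|M|_{S,t}$. So it contains $z$, while $R$ does not.

\begin{lem}\label{round}
If $g$ is primitive and $M$ is $1$-balanced, then $w(M)\leq5^{n-1}\ep(M)$.
\end{lem}

\begin{proof}
Write $B=B_M$. Let $e(t)$ be the local dimension of $B(y,t)$ at the generic point $y$. It does not depend on $y$. If $t>\ep(M)$, some curve through $y$ has $M$-degree less than $t$ times its multiplicity at $y$, so $e(t)\geq1$. If $t<w(M)$, then $e(t)<n$. Hence, if the lemma fails, there is $t$ with
$$0<e(t)=e(5t)=:e<n.$$

Let $W$ be a component of $B(y,t)$ of dimension $e$ through $y$. It is also a component of $B(y,5t)$. Let $z\in W$ be a generic point of $Y$ lying on no other component of $B(y,5t)$. Such points are dense in $W$. By Lemma \ref{diff},
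$$B(z,t)\subseteq B(z,4t)\subseteq B(y,5t).$$
The first set has dimension $e$ at $z$. So $W$ is the only component through $z$ of each of the first two sets.

Now apply $\Aut(\C/k)$. Every generic point $y$ lies on a unique component $W_y$ of $B(y,t)$, and this is also the unique component of $B(y,4t)$ through $y$. Moreover $W_z=W_y$ for a dense set of $z\in W_y$. By \eqref{transport}, the strict transform of $W_y$ under $g$ is $W_{g(y)}$.

The variety $W_y$ is defined over $k(y)$. So its Chow coordinates are the values at $y$ of rational functions, which generate a subfield $F\subseteq k(Y)$. As $W_y$ and $W_{g(y)}$ have the same field of definition over $k$, we have $g^*F=F$. As $y\in W_y\neq Y_\C$, we have $F\neq k$. The functions of $F$ are constant on $W_y$, so $F$ has transcendence degree less than $n$. This contradicts primitivity.
\end{proof}

\begin{lem}\label{zero}
Given $n$, $v$ and $\eta>0$, every large enough integer $N$ has the following property. Let $g$ be a birational self-map of an $n$-dimensional variety $Y$ with no invariant function. Let $M$ be $N$-balanced, with $\ep(M)\geq1$ and $M^n\leq v$. Then for $y$ generic and $S=\{y,g(y),\dots,g^N(y)\}$, the set $|M|_{S,\eta}$ is empty.
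\end{lem}

\begin{proof}
We may assume $\eta\leq1$. Suppose that $|M|_{S,\eta}\neq\emptyset$, and set $N_0:=\lfloor N/n\rfloor$. For $0\leq r\leq n$ put
$$S_r:=\{g^i(y):0\leq i\leq rN_0\},\qquad t_r:=8^{r-n}\eta,\qquad B_r:=B_M(S_r,t_r).$$
Then $y\in B_0\subseteq\dots\subseteq B_n\neq Y_\C$. Let $e_r$ be the largest dimension of a component of $B_r$ containing a generic point. There is $r<n$ with $e_r=e_{r+1}=:e$.

Choose such a component $W$ of $B_r$ of dimension $e$. Let $W_j$ be its strict transform under $g^j$, for $0\leq j\leq N_0$. The $W_j$ are distinct by (AC). By \eqref{transport} they lie in $B_M(S_{r+1},4t_r)$, so they are components of $B_{r+1}$. By Lemma \ref{diff}, every member of $|M|_{S_{r+1},t_{r+1}}$ has multiplicity at least $t_0$ along each $W_j$.

Define effective cycles $Z_0=Y_\C,Z_1,\dots,Z_{n-e}$ as follows. Intersect $Z_i$ with a member of $|M|_{S_{r+1},t_{r+1}}$ containing none of its components, and keep only the components that contain some $W_j$. Such a member exists for $i<n-e$, since each component of $Z_i$ strictly contains a component of $B_{r+1}$.

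The cycle $Z_i$ has multiplicity at least $t_0^i$ along each $W_j$. As $M$ is nef, $M^{n-i}\cdot Z_i\leq M^n$. Thus
$$v\geq t_0^{n-e}\sum_jM^e\cdot W_j\geq(N_0+1)\,t_0^n.$$
This is false for large $N$.
\end{proof}

\subsection{Vanishing of tensors}

\begin{lem}\label{tensor}
Let $A$ be a nef divisor on $Y$ such that $D:=K_Y+A$ is big. Let $P$ be an integral divisor on $Y$ with $P\leq bD$, where $b>0$. If a nonzero section of $\Omega_{Y_\C}^{\otimes a}\otimes\sO(P)$ vanishes to order at least $\nu$ at each point of $S$, then
$$\nu\leq a(n-1)+(a+b)\,w(D,S).$$
\end{lem}

\begin{proof}
We may take $\nu$ to be an integer. Let $\tilde Y$ be the blow-up of $S$, with exceptional divisor $E$, and let $\alpha$ be a movable curve class on $\tilde Y$.

We use the following theorem of Campana and P\u aun \cite[Theorem 1.3]{CP}. If $(\tilde Y,\Delta)$ is a smooth log canonical pair with $K_{\tilde Y}+\Delta$ pseudoeffective, then every quotient of its orbifold cotangent bundle has nonnegative degree on the pull-back of $\alpha$. This bundle lives on a finite cover. It contains the pull-back of $\Omega_{\tilde Y}$, and its determinant is the pull-back of $K_{\tilde Y}+\Delta$. So every subsheaf of $\Omega_{\tilde Y}$ has degree at most $(K_{\tilde Y}+\Delta)\cdot\alpha$.

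Take for $\Delta$ a general ample $\Q$-divisor whose class tends to $A$. We get
$$\mu_{\alpha,\max}(\Omega_{\tilde Y})\leq(K_{\tilde Y}+A)\cdot\alpha=(D+(n-1)E)\cdot\alpha.$$
The maximal slope is additive under tensor products \cite{GKP}. Our section gives an injection $\sO(\nu E-P)\to\Omega_{\tilde Y}^{\otimes a}$. Hence $(a+b)D-(\nu-a(n-1))E$ has nonnegative degree on every movable class. By \cite{BDPP} it is pseudoeffective.
\end{proof}

\section{Points with prescribed local behavior}\label{seclocal}

In this section $K_0$ is a finitely generated extension of $\Q$, and $X$ is a smooth geometrically irreducible variety of dimension $d$ over $K_0$. Recall that a finitely generated subring of $K_0$ embeds in $\Z_p$ for infinitely many primes $p$ \cite{Cas}. The first statement is well known; see \cite{Am} and \cite[Section 3]{X25}.

\begin{pro}\label{amerik}
Let $f$ be a birational self-map of $X$ and let $X^0\subseteq X$ be a dense open subset. There are a prime $p$, an embedding $K_0\to\Q_p$, an integer $n\geq1$ and a nonempty open set $U\subseteq X^0(\bar\Q_p)$ with the following property. For $x\in U$, the orbit of $x$ is well defined and stays in $X^0$, and the Zariski closure of $\{f^{nj}(x):j\geq0\}$ is irreducible.
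\end{pro}

\begin{proof}
Shrink $X^0$ so that $f$ is \'etale on it. Spread out over a finitely generated ring, and embed this ring in $\Z_p$ with $p\geq3$. By Hrushovski's theorem, as applied in \cite{Am}, the reduction of $f$ has a periodic orbit in the reduction of $X^0$. The residue class of a point of this orbit contains a polydisc $U$ on which some $f^n$ is given by power series congruent to the identity modulo $p$.

By \cite[Theorem 1]{Po}, for $x\in U$ the map $j\mapsto f^{nj}(x)$ is given by power series converging on the closed unit disc. Such series form a domain, and a nonzero one has finitely many zeros. So the ideal of the $f^n$-orbit is prime.
\end{proof}

Points algebraic over $K_0$ are dense in $U$. In particular, there are always $k$-points whose orbit stays in $X^0$.

\begin{lem}\label{approx}
Let $p_1\neq p_2$ be primes. For $i=1,2$, let $\iota_i:K_0\to\Q_{p_i}$ be an embedding and let $U_i\subseteq X(\bar\Q_{p_i})$ be a nonempty open set. Let $K_1/K_0$ be a finite extension. Then there are a finite extension $L/K_0$ linearly disjoint from $K_1$, a point $x\in X(L)$, and extensions $L\to\bar\Q_{p_i}$ of the $\iota_i$ which send $x$ into $U_i$.
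\end{lem}

\begin{proof}
After shrinking $X$, there is an \'etale map $\psi=(\psi_1,\dots,\psi_d):X\to\A^d$. Let $\A^{dn}$ be the space of tuples $Q=(Q_1,\dots,Q_d)$ of monic polynomials of degree $n$. Let $\Omega_i\subseteq\A^{dn}(\Q_{p_i})$ be the set of $Q$ for which some choice of a root of each $Q_j$ gives a point of the open set $\psi(U_i)$. It is open by continuity of roots, and it is nonempty for large $n$.

The variety
$$I:=\{(x,Q):\ Q_j(\psi_j(x))=0\text{ for all }j\}\simeq X\times\A^{d(n-1)}$$
is geometrically irreducible, and it is quasi-finite and dominant over $\A^{dn}$. Let $s$ be a transcendence basis of $K_1/\Q$. Birationally, $I_{K_1}$ is defined by an irreducible polynomial in $\Q[Q,s,T]$.

By Hilbert's irreducibility theorem with weak approximation \cite[Chapter 9]{La}, \cite[Theorem 3.5.3]{Se}, we can specialize $Q$ to a point of $\A^{dn}(\Q)\cap\Omega_1\cap\Omega_2$, outside any given hypersurface, so that this polynomial stays irreducible. The fiber of $I$ over such a point is $\Spec L$, where $L\otimes_{K_0}K_1$ is a field. By the definition of $\Omega_i$, this fiber has a $\bar\Q_{p_i}$-point in $U_i$.
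\end{proof}

\section{Isogenies and periods}\label{secisog}

A \emph{group curve} means $\G_a$, $\G_m$ or an elliptic curve. We write the group law additively.

\begin{lem}\label{cover}
Let $G$ be a group curve over a field $L$ of characteristic $0$, and let $\delta\in G(L)$ have infinite order. Let $\pi:G'\to G$ be a finite map from a smooth geometrically irreducible curve with a point $o\in G'(L)$. Let $g$ be an automorphism of $G'$ with $\pi\circ g=\pi+\delta$. Then $G'$ is a group curve with origin $o$, the map $\varphi:=\pi-\pi(o)$ is an isogeny, and $g$ is the translation by a point $\delta'\in G'(L)$ with $\varphi(\delta')=\delta$.
\end{lem}

\begin{proof}
The branch locus of $\pi$ is finite and invariant under translation by $\delta$, so it is empty. A pointed, geometrically connected, finite \'etale cover of a group curve is an isogeny. Set $\delta':=g(o)$. Then $g-\delta'$ is a deck transformation fixing $o$, so it is the identity.
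\end{proof}

\begin{lem}\label{kummer}
Let $G$ be a group curve over a finitely generated extension $K_0$ of $\Q$, and let $\delta\in G(K_0)$ have infinite order. For infinitely many primes $\ell$ there is a finite extension $K_\ell/K_0$ with the following property. If $L/K_0$ is linearly disjoint from $K_\ell$, and $\varphi:G'\to G$ is an isogeny of group curves over $L$ with $\delta\in\varphi(G'(L))$, then $\ell\nmid\deg\varphi$.
\end{lem}

\begin{proof}
For $\G_a$ there is nothing to prove. In the other cases, $G(K_0)$ modulo torsion is a free abelian group \cite{La}. So $\delta\notin\ell G(K_0)$ for all large $\ell$.

The Galois module $G[\ell]$ is irreducible for infinitely many $\ell$. This is clear for $\G_m$. For an elliptic curve, embed $K_0$ in some $\Q_r$ over which $G$ has good reduction. As $r$ is prime, the characteristic polynomial of Frobenius has negative discriminant. So it is irreducible modulo infinitely many $\ell$.

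Choose $\ell$ with both properties. Let $K_\ell$ be the Galois extension generated by all points $\gamma$ with $\ell\gamma=\delta$. Both properties persist over $L$. If $\ell$ divides $\deg\varphi$, then $\varphi(G'[\ell])$ is a proper submodule of $G[\ell]$, so it is zero. Then $\varphi$ is divisible by $\ell$, and $\delta\in\ell G(L)$. This is a contradiction.
\end{proof}

\begin{lem}\label{periods}
Let $S$ be a smooth projective rational surface over $\bar\F_p$, with $p\geq5$. Let $h$ be an automorphism of $S$ whose action on $\Pic(S)$ has infinite order and spectral radius $1$. Then every large enough prime $\ell$ divides the period of some point of $S(\bar\F_p)$.
\end{lem}

\begin{proof}
By Gizatullin's theorem \cite{Gi} (see also \cite{CD}), $h$ permutes the fibers of a morphism $S\to\P^1$ whose generic fiber is a smooth curve of genus one. Everything is defined over some $\F_q$. Let $F:=\F_q(\P^1)$, and let $J/F$ be the Jacobian of the generic fiber.

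We may replace $h$ by an iterate. Then it acts trivially on the base, and it acts on the generic fiber as the translation by a point $P\in J(F)$ of infinite order. For almost all closed points $s\in\P^1$, the period of any point above $s$ is the order of $P(s)$.

Suppose that $\ell\neq p$ divides none of these orders. Then $P(s)$ is divisible by $\ell$ over the residue field of $s$. We apply the usual local--global argument for divisibility; compare \cite{DZ}. Let $F'$ be generated by all the $\ell$-th division points of $P$, and let $\kappa\in H^1(\Gal(F'/F),J[\ell])$ be the Kummer class of $P$. By Chebotarev's theorem, $\kappa$ vanishes on every cyclic subgroup.

The restriction of $\kappa$ to $\Gal(F'/F(J[\ell]))$ is an injective homomorphism, so this group is trivial. Thus $\Gal(F'/F)$ embeds in $\mathrm{GL}_2(\F_\ell)$, and its Sylow $\ell$-subgroup is cyclic. Restriction to that subgroup is injective on $H^1$. Hence $\kappa=0$ and $P\in\ell J(F)$. As $J(F)$ is finitely generated, this happens for only finitely many $\ell$.
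\end{proof}

\part{The existence of Zariski dense orbits}\label{part2}

\section{Translation factors}\label{sectrans}

In this section $X$ is smooth and projective, of any dimension $d\geq1$.

\begin{thm}\label{factor}
Let $f$ be a birational self-map of $X$ with $\la_1(f)=1$ and no invariant function. Then some iterate of $f$ has a factor $b\mapsto b+\delta$, where $\delta$ generates a Zariski dense subgroup of a connected commutative algebraic group $G$ of positive dimension.
\end{thm}

We first construct balanced divisors whose size does not depend on $N$.

\begin{lem}\label{normalize}
Suppose that $f$ is primitive and $\la_1(f)=1$. There is an integer $C$ with the following property. For every $N\geq1$ there are a model $X_0$, a nef divisor $A$ on $X_0$, and an $N$-balanced divisor $M\leq K_{X_0}+A$ on $X_0$, such that
$$\ep(M)\geq1,\qquad w(M)\leq C,\qquad w(K_{X'}+A,S)=w(M,S)$$
for all $S$ and all models $X'$ dominating $X_0$.
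\end{lem}

\begin{proof}
Let $L$ be ample on $X$, and set $L_i:=(f^i)^*L$. By Siu's inequality \cite[2.2.15]{Laz}, $L_i\leq c_iL$, where $c_i$ grows subexponentially as $i\to\pm\infty$. For a rational $\rho\in(0,1)$, put $H:=\sum_{|i|\leq R}\rho^{|i|}L_i$. This divisor is nef and big, and
$$(f^{\pm1})^*H\leq(\rho^{-1}+\rho^Rc_{\pm(R+1)})\,H.$$
Take $\rho$ close to $1$ and then $R$ large. We get $(f^j)^*H\leq2H$ for $|j|\leq N$.

Let $t_0\geq0$ be the least number such that $K_{X'}+t_0H$ is pseudoeffective. It does not depend on the model $X'$ carrying $H$. Let $t>2t_0$ be rational. Then $K_{X'}+tH$ is big, and its section ring is finitely generated by \cite{BCHM}. So on every model $X'$ dominating a suitable $X_0$ we have
$$K_{X'}+tH\sim_\Q M_t+E'.$$
Here $M_t$ is a big semiample divisor on $X_0$, and $E'\geq0$ is contained in every effective divisor $\Q$-linearly equivalent to $K_{X'}+tH$. In particular, $M_t$ and $K_{X'}+tH$ have the same widths.

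We check that $M_t$ is $N$-balanced. Let $|j|\leq N$, and choose $X'$ so that $f^j:X'\to X_0$ is a morphism. Since $t>2t_0$,
$$(f^j)^*M_t\leq K_{X'}+2tH\leq3(K_{X'}+tH).$$
So $4(K_{X'}+tH)-(f^j)^*M_t$ is big, hence equivalent to an effective divisor $T$. Add to $T$ a general divisor equivalent to the semiample divisor $(f^j)^*M_t$. The sum contains $4E'$, so $T$ does too. Therefore $4M_t-(f^j)^*M_t\sim_\Q T-4E'$ is effective.

Next we bound $w(M_t)$ for one value of $t$. If $t_0=0$, take $t$ so small that $tH\leq L$. Then $w(M_t)\leq w(K_X+L)$.

If $t_0>0$, take $t\in(2t_0,4t_0)$. Then $4K_{X_0}+tH$ is not pseudoeffective. By \cite{BDPP}, it has negative degree on a covering family of curves $\Gamma$. Hence
$$0\leq M_t\cdot\Gamma\leq(K_{X_0}+tH)\cdot\Gamma<-3K_{X_0}\cdot\Gamma.$$
By the Miyaoka--Mori theorem \cite[Theorem II.5.8]{Ko}, every point of $\Gamma$ lies on a rational curve of $M_t$-degree at most $2d\,(M_t\cdot\Gamma)/(-K_{X_0}\cdot\Gamma)\leq6d$. So $\ep(M_t)\leq6d$, and Lemma \ref{round} gives $w(M_t)\leq6d\cdot5^{d-1}$.

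In both cases $w(M_t)\leq C_0$ for some $t$, where $C_0\geq5^{d-1}$ is an integer independent of $N$. The function $t\mapsto w(K_{X'}+tH)$ is continuous and unbounded. So there is a rational $t>2t_0$ with $C_0\leq w(M_t)\leq2C_0$. Take $A:=tH$, $M:=M_t$ and $C:=2C_0$. Then $\ep(M)\geq1$ by Lemma \ref{round}.
\end{proof}

\begin{pro}\label{square}
If $f$ is primitive and $\la_1(f)=1$, then $f\times f$ has a nonconstant invariant rational function.
\end{pro}

\begin{proof}
Suppose that $g:=f\times f$ has no invariant function. Then neither has $f$. With $C$ as in Lemma \ref{normalize}, set
$$C_1:=d+6C,\qquad c:=\frac1{3C_1},\qquad\eta:=\frac c{2d+10}.$$
Choose $N$ so that Lemma \ref{zero} holds for this $\eta$, for $v=\binom{2d}dC^{2d}$, and for both $n=d$ and $n=2d$. Let $X_0$, $A$ and $M$ be given by Lemma \ref{normalize}.

The divisor $\sM:=\mathrm{pr}_1^*M+\mathrm{pr}_2^*M$ is $N$-balanced for $g$. It satisfies $\ep(\sM)\geq1$ and $\sM^{2d}\leq v$. So Lemma \ref{zero} applies to both $(f,M)$ and $(g,\sM)$.

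Choose a model $X'$ such that $f^i:X'\to X_0$ is a morphism for $0\leq i\leq N$. Set $M_i:=(f^i)^*M$ and $D:=K_{X'}+A$. Then $M_0\leq D$ and $M_i\leq4D$. For $m$ large and divisible, let $\sH:=H^0((X_0\times X_0)_\C,m\sM)$ and $h:=\dim\sH$. As $M^d\geq1$, we have $h\geq(1+o(1))\,m^{2d}/d!^2$.

\smallskip
\emph{Step 1. For each $0\leq l\leq N$, the sections in $\sH$ vanishing to order at least $cm$ along the graph $\Gamma_l$ of $f^l$ form a subspace of dimension at least $h/2$.}

Pull $\sH$ back to $X'\times X'$ by $\mathrm{id}\times f^l$, and filter it by the order of vanishing along the diagonal. The $a$-th graded piece embeds in
$$H^0\big(X'_\C,\ \Sym^a\Omega\otimes\sO(mM_0+mM_l)\big).$$
Let $a\leq m$. By Lemma \ref{tensor} with $b=5m$, a nonzero section of this bundle vanishes to order at most $C_1m$ at a generic point. So the space of sections has dimension at most $\binom{a+d-1}{d-1}\binom{C_1m+d}d$. The sum of these numbers over $a<cm$ is
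$$(1+o(1))\,(cC_1)^d\,m^{2d}/d!^2.$$
This is at most $h/2$ for large $m$.

\smallskip
\emph{Step 2. The determinant.}

Fix a generic point $x$ of $X$. Let $\sJ_i$ be the bundle of jets of order at most $\eta m$ of the line bundle $(g^i)^*\sO(m\sM)$ on $X'\times X'$, restricted to $\{x\}\times X'$. Set $\sJ:=\bigoplus_{i=0}^N\sJ_i$. A section $s\in\sH$ defines a section $j(s)$ of $\sJ$, formed by the jets of the $(g^i)^*s$. For a basis $s_1,\dots,s_h$ of $\sH$, put
$$\Theta:=j(s_1)\wedge\dots\wedge j(s_h)\in H^0(X'_\C,\textstyle\bigwedge^h\sJ)\subseteq H^0(X'_\C,\sJ^{\otimes h}).$$
Up to a nonzero scalar, $\Theta$ does not depend on the basis.

Choose $y$ such that $(x,y)$ is generic in $X\times X$. By Lemma \ref{zero} for $g$, the map $s\mapsto j(s)(y)$ is injective. Hence $\Theta\neq0$.

Each graph $\Gamma_l$ is invariant under $g$. So if $s$ vanishes to order at least $cm$ along $\Gamma_l$, then so does every $(g^i)^*s$. In that case $j(s)$ vanishes to order at least $(c-\eta)m$ at $f^l(x)$. For each $l$ in turn, use a basis adapted to the subspace of Step 1. We find that $\Theta$ vanishes to order at least
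$$\nu:=\tfrac12\,hm\,(c-\eta)$$
at every point of $S:=\{x,f(x),\dots,f^N(x)\}$.

\smallskip
\emph{Step 3. The contradiction.}

The bundle $\sJ$ has a filtration by subbundles whose quotients have the form $\Sym^a\Omega_{X'}\otimes\sO(mM_i)$ with $a\leq\eta m$. So $\sJ^{\otimes h}$ has a filtration by subbundles whose quotients embed in bundles
$$\Omega_{X'}^{\otimes a}\otimes\sO(P),\qquad a\leq hm\eta,\quad P\leq4hmD.$$
Take the smallest term of this filtration that contains $\Theta$, and project $\Theta$ to the corresponding quotient. We get a nonzero section of one of these bundles, vanishing to order at least $\nu$ on $S$.

By Lemma \ref{zero} for $f$, we have $w(D,S)=w(M,S)\leq\eta$. Apply Lemma \ref{tensor} and divide by $hm$. This gives
$$\tfrac12(c-\eta)\leq\eta(d-1)+(\eta+4)\eta\leq(d+4)\eta.$$
So $c\leq(2d+9)\eta$, contrary to the choice of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor}]
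Replace $f$ by a factor of minimal positive dimension, so that it is primitive. By Proposition \ref{square}, $f\times f$ has a nonconstant invariant function, while $f$ has none.

In this situation, the main theorem of Bell--Moosa--Satriano \cite{BMS} gives a factor $Y$ of positive dimension on which $f$ acts as an element $\gamma$ of an algebraic group of automorphisms. After passing to an iterate, the Zariski closure of $\langle\gamma\rangle$ is connected and commutative. It has no nonconstant invariant function on $Y$, so by Rosenlicht's theorem it has a dense orbit. This orbit is the required group $G$.
\end{proof}

\section{Fibrations over a group curve}\label{secfib}

In this section and the next, $f$ is a birational self-map of a threefold $X$, with $\la_1(f)=1$ and no invariant function. We also make the following assumptions.
\begin{itemize}
\item[(A1)] There is a dominant map $\pi:X\dashrightarrow G$ to a group curve, with geometrically irreducible generic fiber, such that $\pi\circ f=\pi+\delta$ for a point $\delta$ of infinite order.
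\item[(A2)] No iterate of $f$ has a factor of dimension two.
\end{itemize}

Set $K:=k(G)$. Let $V$ be a smooth projective surface over $K$ with function field $k(X)$. Then $f$ induces a birational self-map $\sigma$ of the scheme $V$, which covers an automorphism of $K$. Equivalently, $\sigma$ is a $K$-birational map from $V$ to a conjugate of $V$. So the usual theory of surfaces applies to it.

Let $N^1(V)$ be the lattice of divisors modulo numerical equivalence, and let $\rho(V)$ be its rank. For $H$ ample on $V$, the numbers $(\sigma^n)^*H\cdot H$ are bounded by a constant times the degrees of the $f^n$. Hence they grow subexponentially.

\begin{pro}\label{regular}
We may choose $V$ so that $\sigma$ is an automorphism. Moreover, either $\sigma^*$ has finite order on $N^1(V)$, or $V_{\bar K}$ is rational.
\end{pro}

\begin{proof}
Let $\Gamma$ be the minimal resolution of the graph of $\sigma$, with projections $p$ and $q=\sigma\circ p$ to $V$. Call a class $\theta\in N^1(V)_\R$ \emph{fixed} if it is nonzero and nef, and $p^*\theta=q^*\theta$. We will use the following remark twice.
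\begin{itemize}
\item[$(*)$] A fixed class $\theta$ is not proportional to the fiber class of a fibration of $V_{\bar K}$ over a curve.
\end{itemize}
Indeed, the function field of that curve would consist of the constants and of the functions whose general fiber has $\theta$-degree zero. It would therefore be stable under $\Gal(\bar K/K)$ and under an extension of $\sigma$. Its intersection with $K(V)$ would contradict (A2).

\smallskip
\emph{Step 1. Some model has a fixed class.}

Choose $V$ so that $\rho(\Gamma)-\rho(V)$ is minimal. Suppose that there are closed points $P_0,\dots,P_n$ with $P_{i+1}=\sigma(P_i)$, such that $\sigma^{-1}$ is undefined at $P_0$ and $\sigma$ is undefined at $P_n$. Take $n\geq0$ minimal. Then the $P_i$ are distinct, and $\sigma$ is a local isomorphism at $P_0,\dots,P_{n-1}$.

Blow up the $n+1$ points $P_i$ in $V$. In $\Gamma$, blow up the $n$ points $p^{-1}(P_i)=q^{-1}(P_{i+1})$ with $i<n$. The map $p$ already factors through the blow-up of $P_n$, and $q$ through the blow-up of $P_0$. So both lift to morphisms between the new surfaces. This contradicts minimality.

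Thus no iterate of $\sigma$ contracts a curve to a point of indeterminacy of $\sigma$. It follows that $(\sigma^n)^*=(\sigma^*)^n$, where $\sigma^*=p_*q^*$. So $\sigma^*$ has spectral radius $1$. It preserves the nef cone, so there is a nonzero nef class $\theta$ with $\sigma^*\theta=\theta$. Write $q^*\theta=p^*\theta-E$, where $E$ is $p$-exceptional. Taking squares gives $E^2=0$. Hence $E=0$, and $\theta$ is fixed.

\smallskip
\emph{Step 2. Regularization.}

Among the models having a fixed class $\theta$, choose one with $\rho(V)$ minimal. Suppose that $\sigma$ is not an automorphism. The maps $p$ and $q$ contract the same number of curves. So there is an exceptional curve of the first kind $\tilde Z\subset\Gamma$, irreducible over $K$, which is contracted by $q$. It is not contracted by $p$, since $\Gamma$ is minimal. The curve $Z:=p(\tilde Z)$ satisfies
$$\theta\cdot Z=0,\qquad K_V\cdot Z\leq K_\Gamma\cdot\tilde Z<0.$$
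By the Hodge index theorem, $Z^2\leq0$.

If $Z^2<0$, then $Z_{\bar K}$ is a disjoint union of $(-1)$-curves. We can contract it, and $\theta$ descends. This contradicts minimality.

If $Z^2=0$, then $h^0(nZ)\to\infty$ by Riemann--Roch. The moving part of $|nZ|$ is nef and orthogonal to $\theta$. So it has square zero and is proportional to $\theta$. It defines a fibration, which contradicts $(*)$.

\smallskip
\emph{Step 3. Rationality.}

Suppose that $\sigma^*$ has infinite order. Its eigenvalues are roots of unity, so after passing to an iterate it is unipotent. Then $(\sigma^n)^*H$ is a nonconstant polynomial in $n$. Its leading coefficient $\theta$ is a rational fixed class, with $\theta^2=\theta\cdot K_V=0$.

Suppose that $V_{\bar K}$ has Kodaira dimension $\kappa\geq0$. Then $\theta$ comes from the minimal model and is orthogonal to its canonical class. This excludes $\kappa=2$. If $\kappa=1$, then $\theta$ is proportional to the fiber of the canonical fibration. On a minimal surface with $\kappa=0$, every nonzero rational nef class of square zero is proportional to the fiber of a genus one fibration. Both cases contradict $(*)$.

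Finally, if $V_{\bar K}$ is ruled over a curve of positive genus, its ruling is unique. This contradicts (A2). So $V_{\bar K}$ is rational.
\end{proof}

From now on, $V$ is as in Proposition \ref{regular}. After a birational change, we may assume that $X$ is smooth and that $\pi:X\to G$ is a projective morphism with generic fiber $V$.

\begin{pro}\label{bounded}
If $\sigma^*$ has finite order, then the union of the periodic curves of $f$ that dominate $G$ is not Zariski dense.
\end{pro}

\begin{proof}
Suppose that it is dense. Extend $\sigma$ to $V_{\bar K}$. The set $\Sigma$ of periodic closed points of $V_{\bar K}$ is then Zariski dense. Choose a very ample divisor $H$ on $V$ whose numerical class is invariant. Let $\sH$ be the projective $\bar K$-scheme of effective divisors numerically equivalent to $H$.

Fix $P_0\in\Sigma$. For a finite set $S\subset\Sigma$ containing $P_0$, let $\sH_S\subseteq\sH$ be the closed set of divisors containing $S$. It is nonempty for $S=\{P_0\}$. Choose $S$ so that $\sH_S$ is minimal among the nonempty sets of this form.

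If $\sH_S$ had positive dimension, its members would cover $V_{\bar K}$. For each $P\in\Sigma$, the set $\sH_{S\cup\{P\}}$ would then be nonempty, and hence equal to $\sH_S$. So a member of $\sH_S$ would contain all of $\Sigma$, which is impossible.

Thus $\sH_S$ is finite. An iterate of $\sigma$ fixing $S$ permutes it, so $P_0$ lies on a periodic curve of $V_{\bar K}$. As $P_0$ was arbitrary, there are infinitely many such curves. They give infinitely many periodic surfaces in $X$, contrary to (C).
\end{proof}

\section{The Painlev\'e case}\label{secpain}

We keep the notation and assumptions of Section \ref{secfib}.

\begin{pro}\label{painleve}
Suppose that $\sigma^*$ has infinite order. Then every dense open subset $X^0\subseteq X$ contains a $k$-point whose orbit is well defined, stays in $X^0$, and does not lie on a curve.
\end{pro}

\begin{proof}
Let $H$ be a $\pi$-ample line bundle. Choose a finitely generated field $K_0\subset k$ over which all the data are defined, including the group curve $G$ and the point $\delta$. Replacing $f$ by an iterate, and shrinking $X^0$ accordingly, we may assume that $\sigma^*$ is unipotent.

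\smallskip
\emph{Step 1. The first prime.}

Proposition \ref{amerik} gives a prime $p_1$, an embedding $K_0\to\Q_{p_1}$, an integer $n$ and an open set $U_1$. The $f$-orbits of points of $U_1$ stay in $X^0$. Replace $f$ by $f^n$ and $\delta$ by $n\delta$. Every point of $U_1$ now has an irreducible orbit closure. We will not change $f$ or $\delta$ again.

\smallskip
\emph{Step 2. The second prime.}

By Proposition \ref{regular}, $V_{\bar K}$ is rational, so $\Pic(V)=N^1(V)$. Hence $(\sigma^*-1)^rH=0$ in $\Pic(V)$ for some $r$. The sequence $(\sigma^j)^*H\cdot H$ is a nonconstant polynomial in $j$.

Spread out over a finitely generated ring $R$ with fraction field $K_0$. We get a smooth group scheme $\sG$ with $\delta\in\sG(R)$, a projective morphism $\pi:\sX\to\sG$ with a relatively ample line bundle $H$, and an open set $\sG^0\subseteq\sG$ which is dense in every fiber over $\Spec R$. We may arrange the following.
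\begin{itemize}
\item Over $\sG^0$, the map $\pi$ is smooth, and its fibers are geometrically rational surfaces.
\item For $1\leq j\leq r$, the map $f^j$ is an isomorphism from $\pi^{-1}(\sG^0)$ onto $\pi^{-1}(\sG^0+j\delta)$.
\item The line bundle $(f^*-1)^rH$ is trivial on $\pi^{-1}(\sG^0)$.
\end{itemize}

Embed $R$ in $\Z_p$ for a prime $p\geq5$ different from $p_1$. Let $m$ be the order of $\delta$ in $\sG(\F_p)$. Choose $\bar b\in\sG(\bar\F_p)$ whose finite orbit $\bar b+\Z\delta$ lies in $\sG^0$. Then $f^m$ induces an automorphism $h$ of the rational surface $S:=\sX_{\bar b}$.

On $S$, the numbers $(f^j)^*H\cdot H$ satisfy the same linear recurrence as on $V$. They also have the same values for $j\leq r$, by flatness. So the two sequences coincide for all $j$. It follows that $h^*$ has infinite order and spectral radius $1$.

By Lemmas \ref{kummer} and \ref{periods}, we can choose a prime $\ell\nmid mp$ as in Lemma \ref{kummer}, and a point $\bar x\in S(\bar\F_p)$, such that
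\begin{equation}\label{divides}
\ell\text{ divides the period of }\bar x\text{ under }f.
\end{equation}
Let $U_2\subseteq X(\bar\Q_p)$ be the set of points reducing to $\bar x$. It is open, and it is nonempty by smoothness. For $x\in U_2$ and $j\geq0$, the point $f^j(x)$ reduces to $f^j(\bar x)$.

\smallskip
\emph{Step 3. The point.}

Apply Lemma \ref{approx} to $U_1$, $U_2$ and the field $K_\ell$ of Lemma \ref{kummer}. We obtain a field $L$, which we embed in $k$ over $K_0$, and a point $x\in X(L)$. By Step 1, the Zariski closure $Z$ of its orbit is geometrically irreducible. It is defined over $L$, and it dominates $G$. It remains to show that $Z$ is not a curve.

Suppose that it is, and let $G'$ be its normalization. Then $G'\to G$ is finite, and $f$ induces an automorphism of $G'$. Choose a point $o$ of the orbit at which $Z$ is smooth. By Lemma \ref{cover}, $G'$ is a group curve with origin $o$, and $f$ acts on it as the translation by some $\delta'\in G'(L)$. Moreover there is an isogeny $\varphi:G'\to G$ over $L$ with $\varphi(\delta')=\delta$. By Lemma \ref{kummer}, its degree $e$ is prime to $\ell$.

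Let $\psi:G\to G'$ be the homomorphism such that $\psi\circ\varphi$ is multiplication by $e$. We use the embedding $L\to\bar\Q_p$ that sends $x$ into $U_2$. Since $m\delta$ reduces to the origin, $mp^j\delta\to0$ as $j\to\infty$. Hence
$$emp^j\delta'=\psi(mp^j\delta)\longrightarrow0.$$
This means that $f^{emp^j}(o)\to o$ in $X(\bar\Q_p)$. For large $j$ these two points have the same reduction, which lies on the cycle of $\bar x$. So the period of $\bar x$ divides $emp^j$. This number is prime to $\ell$, contrary to \eqref{divides}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

Let $f$ be a birational self-map of a threefold $X$ with no invariant function. Consider the following property.
\begin{itemize}
\item[(P)] Every dense open subset $X^0\subseteq X$ contains a $k$-point whose orbit is well defined, stays in $X^0$, and has Zariski closure of dimension at least two.
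\end{itemize}

Property (P) implies the theorem. Indeed, by (C) we may shrink $X^0$ so that it meets no periodic surface and $f$ is an open immersion on it. If an orbit contained in $X^0$ had a closure of dimension two, this closure would have a periodic surface as a component. So the orbit given by (P) is Zariski dense.

Property (P) is birationally invariant. If it holds for $f^n$, then it holds for $f$: apply it to the set of points whose first $n$ images are defined and lie in $X^0$. We now prove (P).

\subsection*{The case $\la_1(f)=1$}
Recall from Section \ref{seclocal} that every dense open set contains the orbit of some $k$-point.

Suppose first that an iterate of $f$ has a factor $g:Y\dashrightarrow Y$ of dimension two. By Theorem \ref{factor} and (C), there is a dense open set $Y^0$, on which $g$ is an open immersion, which contains no finite orbit and meets no periodic curve. Every $g$-orbit contained in $Y^0$ is Zariski dense. Shrink $X^0$ so that it maps into $Y^0$. Then any orbit contained in $X^0$ satisfies (P).

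So we may assume (A2). After passing to an iterate, let $X\dashrightarrow G$ be given by Theorem \ref{factor}. If $\dim G\geq2$, any orbit contained in the domain of this map satisfies (P).

If $\dim G=1$, replace $G$ by its normalization in the algebraic closure of $k(G)$ inside $k(X)$. By Lemma \ref{cover}, this is again a group curve on which $f$ acts by a translation. So (A1) holds, and Proposition \ref{regular} applies.

If $\sigma^*$ has finite order, Proposition \ref{bounded} lets us shrink $X^0$ so that it meets no periodic curve dominating $G$, and so that $f$ is an open immersion on it. Again, any orbit contained in $X^0$ satisfies (P). If $\sigma^*$ has infinite order, then (P) is Proposition \ref{painleve}.

\subsection*{The case $\la_1(f)>1$}
We deduce this case from \cite{MX}. We may assume that $X$ is smooth and projective, and that $f$ is an open immersion on $X^0$.

Suppose first that $k=\bar\Q$. Apply \cite[Theorem 3.1]{MX} to the quasi-projective variety $X^0$. It gives a point $x$ whose orbit stays in $X^0$, and for which $\lim_n\max\{1,\mathrm{ht}(f^n(x))\}^{1/n}$ is as close to $\la_1(f)$ as we wish. Here $\mathrm{ht}$ is an ample height. Along an orbit of an automorphism of a curve, heights are $O(n^2)$. So the orbit of $x$ does not lie on a curve. This argument does not use the absence of invariant functions.

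For general $k$, spread out $(X,X^0,f)$ to a smooth family over a $\bar\Q$-variety $T$ whose function field lies in $k$. Dynamical degrees are lower semicontinuous in families \cite{X24}. So there is $t\in T(\bar\Q)$ such that $f_t$ is birational and $\la_1(f_t)>1$. Choose $x_t\in X^0_t(\bar\Q)$ as above.

By smoothness, $x_t$ is the specialization of a point $x\in X^0(k)$. The orbit of $x$ specializes to that of $x_t$, so it is well defined and stays in $X^0$. The rank of the evaluation of forms of a given degree on an orbit can only drop under specialization. Comparing Hilbert functions, we see that the orbit closure of $x$ has dimension at least two. This proves (P), and with it Theorem \ref{main}. \qed

\begin{rem}\label{remBG}
Bell and Ghioca \cite{BG} conjecture that, when $\la_1(f)=1$ and there is no invariant function, the proper invariant subvarieties do not form a Zariski dense set. For such maps of threefolds, outside the Painlev\'e case, the proof above shows that \emph{every} orbit contained in a suitable open set is Zariski dense. In the Painlev\'e case we construct dense orbits, but we do not prove that the periodic curves fail to be dense.
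\end{rem}

\end{document}
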